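\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sk}{\mathscr{S}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\im}{Im}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Symmetry of planar Skyrmions]{Evolution of circles of latitude\\
and the symmetry of planar Skyrmions}
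\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58E20; Secondary 49K20, 35Q51}
\keywords{Baby Skyrme model, hedgehog, radial symmetry, circular means}

\begin{abstract}
Since the 1990s it has been accepted, on numerical evidence, that the energy
of the planar (baby) Skyrme model is minimized in degree one by a rotationally
symmetric mapping, the hedgehog. We prove this for all values of the coupling
constants and for every potential $P(1-u_3)$ such that $P(s)/s^4$ is
nonincreasing. The standard mass term and the easy-axis potential are
included. The minimizer is unique up to translations and rotations, and every
minimizing sequence converges to it modulo these symmetries. For the proof we
follow the preimages of the circles of latitude. Their mean radius controls
the energy through a convex functional of one variable, and the hedgehog turns
this estimate into an equality.
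\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Overview}

A mapping $u=(u_1,u_2,u_3)$ of the plane into the unit sphere
$\Sp\subset\C\times\R$ with square integrable differential has an integer
degree
\[
\deg u=\frac1{4\pi}\iint_\C J,\qquad J=\langle u,u_y\times u_x\rangle .
\]
Since $\norm{Du}^2\ge2\abs J$, its Dirichlet integral is at least
$8\pi\abs{\deg u}$. In degree one the minimizers are the M\"obius
transformations~\cite{BP}, and they come in all sizes. Adding a potential term
does not select a size: under $u(z)\mapsto u(z/t)$ that term is multiplied by
$t^2$, so minimizing sequences collapse to a point. The integral of $J^2$ is
multiplied by $t^{-2}$ and prevents the collapse. This leads to the planar, or
baby, Skyrme energy
\begin{equation}\label{energy}
\E[u]=\frac12\iint_\C\Big(\norm{Du}^2+J^2+P(w)\Big),\qquad w=1-u_3 .
\end{equation}
Throughout the paper $P$ is continuous on $[0,2]$, positive on $(0,2)$, and
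$P(0)=0$. A coupling constant in front of $J^2$ can be moved into $P$ by a
dilation. The potentials most often studied are
\begin{equation}\label{standard}
P(s)=\mu s,\qquad \mu s^2,\qquad \mu s^4,\qquad \mu s(2-s),\qquad\quad\mu>0,
\end{equation}
see \cite{PSZ}, \cite{LY}, \cite{LPZ} and \cite{We}, respectively.

Let $\Sk_d$ be the class of mappings of finite energy and degree $d$ which
tend to the north pole at infinity; the precise definition is in
Section~\ref{background}. A \emph{hedgehog} is a mapping of the form
\[
u(re^{i\theta})=\big(e^{i\theta}\sin f(r),\ \cos f(r)\big),\qquad
f(0)=\pi,\quad f(\infty)=0 .
\]
The physical literature identifies the basic soliton of the model with a
hedgehog. In doing so it relies on the following statement, the planar
counterpart of the well-known conjecture for Skyrme's model in three
dimensions.

\begin{conjecture}\label{conj}
For the potentials~\eqref{standard} the minimum of $\E$ in $\Sk_1$ is attained
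by a hedgehog.
\end{conjecture}

The best known explicit lower bound is that of Izquierdo, Rashid, Piette and
Zakrzewski~\cite{IRPZ}, see also~\cite{IW}:
\begin{equation}\label{bog}
\E[u]\ge\abs{\deg u}\left(4\pi+2\pi\int_0^2\sqrt{P(s)}\,ds\right).
\end{equation}
Existence of a minimizer of degree one for $P=\mu s^2$ was proved by Lin and
Yang~\cite{LY} under a restriction on $\mu$, which Li and Zhu~\cite{LZ}
removed. These are compactness arguments and do not determine the shape of
the minimizer. Radial symmetry is known for several neighboring problems: the
Ginzburg--Landau vortex in the plane~\cite{Mi} and in a ball~\cite{CLWY,IN},
and magnetic skyrmions~\cite{DMSS}. The last of these is the closest to our
subject; there the collapse is prevented by a chiral term instead of $J^2$.

\subsection{The hedgehog bound}
Equality in~\eqref{bog} requires $u$ to be conformal with $J^2=P(w)$. In
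degree one this happens only for $P=\mu s^4$, and as far as we know this has
been the only settled case of Conjecture~\ref{conj}. We settle the others.

\begin{theorem}\label{thmain}
Let $\mu>0$, and let $P(s)=\mu s^\alpha$ with $0<\alpha\le4$ or
$P(s)=\mu s(2-s)$. Then the minimum of $\E$ in $\Sk_1$ is attained by a
hedgehog.
\end{theorem}

Neither the smoothness nor the monotonicity of $P$ plays any role. The only
property we use is that
\begin{equation}\label{hyp}
s\mapsto \frac{P(s)}{s^4}\quad\text{is nonincreasing on }(0,2).
\end{equation}
Thus Theorem~\ref{thmain} is contained in the next result.

\begin{theorem}\label{thgen}
Assume~\eqref{hyp}. There is a hedgehog $u_\circ\in\Sk_1$ such that
\[
\E[u]\ge\E[u_\circ]\qquad\text{for all } u\in\Sk_d,\quad d\ne0 .
\]
The inequality is strict if $\abs d\ge2$.
\end{theorem}

For $P=\mu s^\alpha$ with $\alpha>4$ our method does not decide the question,
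see Remark~\ref{limit}.

\subsection{Extremal mappings}
The energy is invariant under translations of the plane and under rotations of
$\Sp$ about the vertical axis. Let $\mathscr O$ be the orbit of $u_\circ$
under these symmetries.

\begin{theorem}[Uniqueness]\label{thuni}
Assume~\eqref{hyp}. The set of minimizers of $\E$ in $\Sk_1$ is $\mathscr O$.
\end{theorem}

\begin{theorem}[Stability]\label{thstab}
Assume~\eqref{hyp}. If $u_k\in\Sk_1$ and $\E[u_k]\to\E[u_\circ]$, then after
suitable translations and rotations
\[
Du_k\to Du_\circ,\qquad J_k\to J_\circ,\qquad
\sqrt{P(w_k)}\to\sqrt{P(w_\circ)}\qquad\text{in }L^2(\C).
\]
\end{theorem}

Our argument has a parallel in the work of Iwaniec, Kovalev and Onninen~\cite{IKO} on the
Nitsche conjecture. They treat a mapping of an annulus as an evolution of
circles and record it by one function, the square of a mean radius. The
problem then becomes a convexity inequality for this function, designed so that
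the radial extremal gives equality. Topology enters through circular means of
the Jacobian.

In our problem the plane has no preferred center. We therefore take the circles
in the target and let them evolve backwards. The circle of latitude
$\{1-u_3=s\}$ is sent to its preimage $\Gamma_s=\{w=s\}$, and the square of
the mean radius of $\Gamma_s$ is defined as
\begin{equation}\label{U}
U(s)=\frac1\pi\,\abs{\{w>s\}},\qquad 0<s<2 .
\end{equation}
We call $p=-\dot U$ the \emph{speed} of the evolution. Put
\[
Q(s)=s(2-s),\qquad
H(t)=\begin{cases}2&\text{if } 0\le t\le1,\\ t+1/t&\text{if } t\ge1,\end{cases}
\]
and $H(\infty)=\infty$. For $d\ge1$ and measurable
$p\colon(0,2)\to(0,\infty)$ the \emph{reduced energy} is
\begin{equation}\label{F}
\F_d[p]=\int_0^2\left\{2d\,H\!\left(\frac{2U_p}{d\,Qp}\right)
+\frac{4d^2}{p}+Pp\right\}ds,\qquad U_p(s)=\int_s^2p .
\end{equation}
The following estimate needs no assumption such as~\eqref{hyp}.

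\begin{theorem}\label{thbound}
If $u\in\Sk_d$, $d\ge1$, has speed $p$, then $0<p<\infty$ almost everywhere
and
\[
\E[u]\ge\frac\pi2\,\F_d[p].
\]
\end{theorem}

The orthogonal decomposition used in~\cite{IKO} is not available here. Its
place is taken by the coarea formula and the isoperimetric inequality, used as
in classical symmetrization~\cite{Ta}. Symmetrization alone does not suffice,
because it can increase the angular part of the Dirichlet integral. This is
the reason for the flat part of $H$. A similar distinction, according to
whether the radial or the angular stretching is larger, appears in~\cite{AIM}.
The decisive step is Proposition~\ref{key}: under~\eqref{hyp} the minimizer of
$\F_1$ keeps the argument of $H$ in $[1,\infty)$.

\section{Background}\label{background}

\begin{definition}
The class $\Sk_d$ consists of all $u\in W^{1,2}_{\rm loc}(\C,\Sp)$ such that
$\E[u]<\infty$, $\deg u=d$, and the sets $\{w>s\}$, $s>0$, have finite area.
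\end{definition}

The last condition is automatic when $P(2)>0$. The reflection
$u_2\mapsto-u_2$ preserves the energy and reverses the degree, so it is enough
to consider $d\ge1$.

We identify vectors in the plane with complex numbers and denote their scalar
product by a dot. On the set $\Omega=\{0<w<2\}$ we introduce the gradient of
the longitude,
\[
v=\frac{u_1\nabla u_2-u_2\nabla u_1}{Q(w)} .
\]
Since $u_1^2+u_2^2=Q(w)$, almost everywhere in $\Omega$ we have
\begin{equation}\label{polar}
\norm{Du}^2=\frac{\abs{\nabla w}^2}{Q(w)}+Q(w)\abs v^2,\qquad
J=\nabla w\cdot iv .
\end{equation}
Outside $\Omega$ the mapping takes only two values, so $Du=0$ almost
everywhere there.

Three standard facts will be used. First, after stereographic projection
$u\in\Sk_d$ becomes a mapping of class $W^{1,2}(\Sp,\Sp)$, and smooth mappings
are dense in this class~\cite{SU}. Hence the degree formula is valid:
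\begin{equation}\label{degree}
\iint_\C\phi(w)\,J=2\pi d\int_0^2\phi(s)\,ds
\end{equation}
for continuous $\phi$. As an identity between two finite measures on $[0,2]$,
it extends to bounded Borel functions $\phi$.

Second, the coarea formula and the isoperimetric inequality
\cite[Theorems 3.40 and 3.46]{AFP} give, for $0<s<t<2$,
\begin{equation}\label{coarea}
\iint_{s<w\le t}\abs{\nabla w}=\int_s^t\Per\{w>\sigma\}\,d\sigma,\qquad
\Per\{w>s\}\ge2\pi\sqrt{U(s)} .
\end{equation}

Third, suppose the areas and perimeters of a sequence of sets converge to
those of a disk. Then suitable translates of these sets converge to the disk
in measure, see~\cite{FMP}. This is needed only for Theorem~\ref{thstab}.

\section{Circular means of an evolution}\label{seccm}

Fix $u\in\Sk_d$, $d\ge1$. If $u$ is a diffeomorphism onto the punctured sphere
with inverse $h$, and $\varphi$ is the longitude, then $U(s)$ is the mean of
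$\im\bar hh_\varphi$ over a circle of latitude. This mean also occurs
in~\cite{IKO}. In general $\Gamma_s$ need not be a curve, so we define
averages over it by differentiation.

Suppose $F$ is integrable over each set $\{s<w<t\}$, $0<s<t<2$. By Lebesgue's
theorem on differentiation of measures, the limit
\[
[F](s)=\lim_{\varepsilon\searrow0}\frac1{\pi\varepsilon}
\iint_{s<w\le s+\varepsilon}F
\]
exists and is finite for almost every $s$. In particular $[1]=p$, and $[F]/p$
is the mean of $F$ over $\Gamma_s$. Passing to the limit in the corresponding
statements for integrals, we find that almost everywhere
\begin{equation}\label{rules}
[\phi(w)F]=\phi\,[F],\qquad [F_1F_2]^2\le[F_1^2]\,[F_2^2],
\end{equation}
where $\phi$ is any continuous function on $(0,2)$. Moreover,
\begin{equation}\label{fubini}
\int_0^2[F]\,ds\le\frac1\pi\iint_\Omega F\qquad\text{for }F\ge0 .
\end{equation}
The difference between the two sides is the mass of the singular part of the
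image of the measure $\pi^{-1}F\,dx\,dy$ under $w\colon\Omega\to(0,2)$. Hence
equality holds in~\eqref{fubini} if $U$ is locally absolutely continuous.

Formulas~\eqref{degree} and~\eqref{coarea} now read
\begin{equation}\label{linear}
[J]=2d,\qquad
\big[\abs{\nabla w}\big]=\frac1\pi\Per\{w>s\}\ge2\sqrt U .
\end{equation}
Let us split the Dirichlet density according to~\eqref{polar},
\[
\big[\norm{Du}^2\big]=A+B,\qquad
A=\frac{[\abs{\nabla w}^2]}{Q},\qquad B=Q\,\big[\abs v^2\big].
\]

\begin{lemma}\label{means}
For almost every $s\in(0,2)$,
\begin{equation}\label{three}
p\,[J^2]\ge4d^2,\qquad
QAp\ge\big[\abs{\nabla w}\big]^2\ge4U,\qquad AB\ge4d^2 .
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{rules} the variance of any square integrable $F$ over $\Gamma_s$ is
nonnegative; that is, $p\,[F^2]\ge[F]^2$. We take $F=J$ and $F=\abs{\nabla w}$
and use~\eqref{linear}. For the third inequality,
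\[
4d^2=[J]^2\le\big[\abs{\nabla w}\abs v\big]^2\le AB .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thbound}]
The first inequality in~\eqref{three} shows that $p>0$ almost everywhere. The
function $H$ was chosen so that
\begin{equation}\label{Hmin}
2d\,H\Big(\frac X{2d}\Big)=\min_{t\ge X}\Big(t+\frac{4d^2}t\Big),\qquad X>0 .
\end{equation}
Since $U$ is nonnegative and nonincreasing, $U\ge U_p$. Therefore
\begin{equation}\label{chain}
A+B\ge A+\frac{4d^2}A\ge2d\,H\Big(\frac{2U}{d\,Qp}\Big)
\ge2d\,H\Big(\frac{2U_p}{d\,Qp}\Big).
\end{equation}
We add $[J^2]\ge4d^2/p$ and $[P(w)]=Pp$, integrate over $(0,2)$, and
apply~\eqref{fubini}.
\end{proof}

\section{Convexity of the reduced energy}\label{secconv}

The right way to interpolate between two evolutions is to take the geometric
mean of their speeds. This device is familiar from geometric programming.

\begin{lemma}\label{convex}
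If $\F_d[p]$ and $\F_d[q]$ are finite, then
\begin{equation}\label{parallelogram}
\begin{split}
\F_d[p]&+\F_d[q]-2\F_d[\sqrt{pq}\,]\\
&\ge\int_0^2\left\{4d^2\Big(\frac1{\sqrt p}-\frac1{\sqrt q}\Big)^2
+P\big(\sqrt p-\sqrt q\,\big)^2\right\}ds .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The last two terms in~\eqref{F} produce exactly the righthand side. For the
first term write $G_p=2U_p/(d\,Qp)$. By the Schwarz inequality
$U_{\sqrt{pq}}\le\sqrt{U_pU_q}$, and so $G_{\sqrt{pq}}\le\sqrt{G_pG_q}$. The
function $x\mapsto H(e^x)=2\cosh x_+$ is convex and nondecreasing. Hence
$2H(G_{\sqrt{pq}})\le H(G_p)+H(G_q)$.
\end{proof}

\begin{proposition}\label{exist}
The functional $\F_d$ has a unique minimizer $p_\circ$. Every minimizing
sequence has a subsequence that converges to $p_\circ$ almost everywhere.
\end{proposition}

\begin{proof}
For $p=s^{-1/2}$ we have $U_p\le C(2-s)$, so the infimum is finite. Let $p_k$
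be a minimizing sequence. By~\eqref{parallelogram} both $p_k^{-1/2}$ and
$\sqrt{Pp_k}$ are Cauchy sequences in $L^2(0,2)$. Thus a subsequence of $p_k$
converges almost everywhere to a positive finite function $p_\circ$. Fatou's
lemma gives $U_{p_\circ}\le\liminf U_{p_k}$. Since $H$ is continuous and
nondecreasing, a second application of Fatou's lemma shows that $p_\circ$ is a
minimizer. Uniqueness follows from~\eqref{parallelogram}.
\end{proof}

\begin{remark}
The estimates $H\ge2$ and $4d^2/p+Pp\ge4d\sqrt P$ turn Theorem~\ref{thbound}
into~\eqref{bog}. Both are equalities only if $p=2d/\sqrt P$ and
$U_p\sqrt P\le d^2Q$. For $P=\mu s$ and $P=\mu s(2-s)$ the latter fails near
$s=0$. For these potentials, then, the bound $\frac\pi2\min\F_d$ is strictly
better than~\eqref{bog} in every degree.
\end{remark}

\section{The extremal evolution}\label{secext}

From now on $p_\circ$ is the minimizer of $\F_1$, and
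\begin{equation}\label{jG}
U_\circ=U_{p_\circ},\qquad j=\frac2{p_\circ},\qquad
G=\frac{2U_\circ}{Qp_\circ}=\frac{U_\circ j}Q .
\end{equation}
Since $\F_1[p_\circ]<\infty$, the function $U_\circ$ is finite, continuous and
positive on $(0,2)$, and $U_\circ(s)\to0$ as $s\to2$. For a hedgehog with
speed $p_\circ$, the function $j$ is the Jacobian and $G$ is the ratio of the
radial stretching to the angular one.

\begin{lemma}\label{EL}
After a change on a set of measure zero, $j$ is positive and continuous on
$(0,2)$, and
\begin{equation}\label{euler}
j^2+j\Big(G-\frac1G\Big)_+=P+\Pi,\qquad\text{where}\quad
\Pi(s)=\int_0^s\frac2{U_\circ}\Big(G-\frac1G\Big)_+ .
\end{equation}
\end{lemma}

\begin{proof}
Put $a=2GH'(G)=2(G-1/G)_+$. Then $0\le a\le2H(G)$, so $a$ is integrable and
$\Pi$ is continuous on $[0,2)$. Let $\xi$ be a bounded measurable function and
$p_t=p_\circ e^{t\xi}$. The logarithmic $t$-derivatives of $p_t$ and $U_{p_t}$
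are bounded by $\sup\abs\xi$. Since $H\in C^1$ and $0\le xH'(x)\le H(x)$,
dominated convergence allows us to differentiate $\F_1[p_t]$ under the
integral sign. At $t=0$ we obtain
\[
\int_0^2\left\{a(s)\Big(\frac1{U_\circ(s)}\int_s^2p_\circ\xi-\xi(s)\Big)
+\Big(Pp_\circ-\frac4{p_\circ}\Big)\xi\right\}ds=0 .
\]
By Fubini's theorem the double integral equals $\int_0^2\Pi p_\circ\xi$. As
$\xi$ is arbitrary, $(P+\Pi)p_\circ=a+4/p_\circ$ almost everywhere. This
is~\eqref{euler}.

In view of~\eqref{jG}, the lefthand side of~\eqref{euler} is the value at
$x=j(s)$ of
\[
x\mapsto x^2+\Big(\frac{U_\circ(s)}{Q(s)}\,x^2-\frac{Q(s)}{U_\circ(s)}\Big)_+ .
\]
This is an increasing homeomorphism of $(0,\infty)$ which depends continuously
on $s$. The righthand side of~\eqref{euler} is positive and continuous. Solving
for $j$ gives the required representative.
\end{proof}

So far we have not used~\eqref{hyp}. It enters only through the next
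statement.

\begin{proposition}\label{key}
If~\eqref{hyp} holds, then $G\ge1$ on $(0,2)$.
\end{proposition}

\begin{proof}
Suppose that $G(s)<1$. Let $\sigma\in(s,2]$ be the largest number such that
$G<1$ on $[s,\sigma)$. On this interval $\Pi$ is a constant $c\ge0$,
and~\eqref{euler} reduces to $j^2=P+c$. By~\eqref{hyp} the function $j(t)/t^2$
is nonincreasing there. Hence
\begin{equation}\label{compare}
\frac1{j(t)}\ge\frac k{t^2}\quad\text{for } s\le t<\sigma,\qquad
\text{where } k=\frac{s^2}{j(s)} .
\end{equation}
We claim that
\[
U_\circ(\sigma)\ge k\Big(\frac2\sigma-1\Big).
\]
If $\sigma=2$, both sides vanish. If $\sigma<2$, then $G(\sigma)=1$. Thus
$U_\circ(\sigma)=Q(\sigma)/j(\sigma)$, and the claim follows
from~\eqref{compare} by continuity. Now
\[
U_\circ(s)=U_\circ(\sigma)+\int_s^\sigma\frac{2\,dt}{j(t)}
\ge k\Big(\frac2\sigma-1\Big)+k\Big(\frac2s-\frac2\sigma\Big)
=\frac{Q(s)}{j(s)} .
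\]
This says that $G(s)\ge1$, contrary to our assumption.
\end{proof}

\begin{example}
Let $P=\lambda^2s^4$, $\lambda>0$. The speed $p=2/(\lambda s^2)$ has
$U_p=(2-s)/(\lambda s)$ and $G\equiv1$. It minimizes the integrand
in~\eqref{F} at every point, so it is $p_\circ$. The corresponding hedgehog is
the conformal mapping with $w=2/(1+\lambda\abs z^2)$, the solution found
in~\cite{LPZ}. Inequality~\eqref{compare} compares the extremal evolution with
one of these conformal evolutions.
\end{example}

\begin{remark}\label{limit}
Let $P=\mu s^\alpha$ with $\alpha>4$, and take $p=2/\sqrt P$. The
inequality in~\eqref{compare} is then reversed, and integration over $(s,2)$
gives $G<1$. So this $p$ is the minimizer, and Theorem~\ref{thbound} yields
nothing beyond~\eqref{bog}, which is not attained. Thus $4$ is the exact limit
of the present method. We make no claim about the symmetry of minimizers for
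$\alpha>4$.
\end{remark}

\section{Proof of Theorems~\ref{thmain} and~\ref{thgen}}

By Lemma~\ref{EL} the function $U_\circ$ is a decreasing $C^1$-diffeomorphism
of $(0,2)$ onto an interval $(0,R^2)$, where $0<R\le\infty$. Define $w_\circ$
by
\[
U_\circ\big(w_\circ(z)\big)=\abs z^2\qquad\text{for } 0<\abs z<R,
\]
with $w_\circ(0)=2$ and $w_\circ(z)=0$ for $\abs z\ge R$. Our hedgehog is
\[
u_\circ(z)=\Big(\sqrt{Q(w_\circ)}\,\frac z{\abs z},\ 1-w_\circ\Big).
\]
It is continuous in $\C$, and of class $C^1$ away from the origin and the
circle $\abs z=R$. For $0<\abs z<R$ we have
$\nabla w_\circ=-j(w_\circ)\,z$ and $v=iz/\abs z^2$. Hence~\eqref{polar} gives
\[
J=j,\qquad
\norm{Du_\circ}^2=\frac{U_\circ j^2}Q+\frac Q{U_\circ}=j\Big(G+\frac1G\Big),
\]
where the functions on the right are evaluated at $w_\circ$. We integrate,
using the area element $\pi p_\circ\,ds$ and the relation $jp_\circ=2$. This
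yields $\iint J=4\pi$ and
\[
\E[u_\circ]=\frac\pi2\int_0^2\left\{2\Big(G+\frac1G\Big)
+\frac4{p_\circ}+Pp_\circ\right\}ds .
\]
Proposition~\ref{key} tells us that $G+1/G=H(G)$. Therefore
\begin{equation}\label{attained}
\E[u_\circ]=\frac\pi2\,\F_1[p_\circ]<\infty .
\end{equation}
Being continuous with square integrable differential off a point and a circle,
$u_\circ$ belongs to $W^{1,2}_{\rm loc}$. Thus $u_\circ\in\Sk_1$.

Now let $u\in\Sk_d$, $d\ge1$, have speed $p$. Formula~\eqref{Hmin} shows that
the first term in~\eqref{F} is nondecreasing in $d$. The second term is
strictly increasing. By Theorem~\ref{thbound} and~\eqref{attained},
\[
\E[u]\ge\frac\pi2\,\F_d[p]\ge\frac\pi2\,\F_1[p]
\ge\frac\pi2\,\F_1[p_\circ]=\E[u_\circ],
\]
and the second inequality is strict if $d\ge2$. This proves
Theorem~\ref{thgen}. The potentials of Theorem~\ref{thmain}
satisfy~\eqref{hyp}.\qed

\section{Proof of Theorem~\ref{thuni}}

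Let $u\in\Sk_1$ and $\E[u]=\E[u_\circ]$. Then $p=p_\circ$ by
Proposition~\ref{exist}, and equality holds throughout~\eqref{chain} for almost
every $s$. Recall that $G\ge1$ and that $H$ is strictly increasing on
$[1,\infty)$. The last equality in~\eqref{chain} therefore gives $U=U_\circ$
almost everywhere. As $U$ is monotone and $U_\circ$ is continuous, this holds
on all of $(0,2)$. The other two equalities, together with~\eqref{three}, give
\[
A=2G,\qquad B=\frac2G,\qquad \big[\abs{\nabla w}\big]=2\sqrt U .
\]
Consider in $\Omega$ the nonnegative functions
\[
F_1=\Big(\abs{\nabla w}-\sqrt{U(w)}\,j(w)\Big)^2,\qquad
F_2=\frac{\abs{\nabla w-U(w)j(w)\,iv}^2}{Q(w)} .
\]
We expand the squares and use~\eqref{rules}, along with $Uj=QG$, $jp=2$ and
$[J]=2$:
\begin{align*}
[F_1]&=QA-4Uj+Uj^2p=0,\\
[F_2]&=A-4G+G^2B=0 .
\end{align*}
Since $U$ is of class $C^1$, equality holds in~\eqref{fubini}. Hence
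\begin{equation}\label{firstorder}
\abs{\nabla w}=\sqrt{U(w)}\,j(w),\qquad \nabla w=U(w)j(w)\,iv
\qquad\text{a.e.\ in }\Omega .
\end{equation}

We next locate the center of $u$. Set $\rho=\sqrt{U(w)}$, where $U(0)=R^2$ and
$U(2)=0$. Let $\rho_n$ be defined in the same way after truncating $w$ to the
interval $[1/n,2-1/n]$. Then $\rho_n\in W^{1,2}_{\rm loc}$. The derivative of
$\sqrt U$ equals $-1/(j\sqrt U)$, so the first equation in~\eqref{firstorder}
gives $\abs{\nabla\rho_n}\le1$. The limit $\rho=\lim\rho_n$ is finite on a set
of positive area. Consequently it has a $1$-Lipschitz representative. The
definition~\eqref{U} of $U$ now reads
\begin{equation}\label{areas}
\abs{\{\rho<r\}}=\pi r^2,\qquad 0<r<R .
\end{equation}

In particular $\inf\rho=0$. Each point of $\{\rho<r/2\}$ is the center of a
disk of radius $r/2$ contained in $\{\rho<r\}$. The latter set has finite area,
so the former is bounded. Thus $\rho$ vanishes at some point, which we move to
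the origin. Then $\rho(z)\le\abs z$, and the open set $\{\rho<r\}$ contains
the disk $\{\abs z<r\}$. By~\eqref{areas} the two sets coincide. This means
that $w=w_\circ$.

The second equation in~\eqref{firstorder} becomes $v=iz/\abs z^2$. It follows
that the unimodular function
\[
\frac{u_1+iu_2}{\sqrt{Q(w_\circ)}}\;\frac{\bar z}{\abs z}
\]
has zero gradient in the connected set $0<\abs z<R$. It is therefore constant,
and $u\in\mathscr O$.\qed

\section{Proof of Theorem~\ref{thstab}}

It suffices to prove the assertion for a subsequence of an arbitrary
minimizing sequence, so we pass to subsequences freely. The quantities
associated with $u_k$ carry the subscript $k$. By Theorem~\ref{thbound} and
Proposition~\ref{exist} we may assume that $p_k\to p_\circ$ almost everywhere.
Then $\liminf U_k\ge U_\circ$. Put
\[
e_k=A_k+\frac4{A_k}+\frac4{p_k}+Pp_k,\qquad
e_\circ=2H(G)+\frac4{p_\circ}+Pp_\circ .
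\]
From~\eqref{chain} we have $\liminf e_k\ge e_\circ$ almost everywhere, so
$(e_\circ-e_k)_+\to0$ in $L^1$ by dominated convergence. On the other hand,
\[
\int_0^2e_k\le\frac2\pi\,\E[u_k]\longrightarrow\int_0^2e_\circ .
\]
Hence $e_k\to e_\circ$ in $L^1$, and we may assume convergence almost
everywhere. Thus $A_k+4/A_k\to2H(G)$. Since $G\ge1$, this implies
$\limsup A_k\le2G$. Now~\eqref{three} gives, for almost every $s$,
\[
4U_\circ\le\liminf4U_k\le\limsup\big[\abs{\nabla w_k}\big]^2
\le2QGp_\circ=4U_\circ .
\]
By~\eqref{linear} we can therefore fix a level $s$ for which the areas and
perimeters of the sets $\{w_k>s\}$ converge to those of a disk of radius
$\sqrt{U_\circ(s)}$. After translations these sets converge in measure to such
a disk.

We may assume that $u_k\to u$ almost everywhere and $Du_k\rightharpoonup Du$
in $L^2(\C)$. The vectors $(u_k)_y\times(u_k)_x=J_ku_k$ are bounded in $L^2$.
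Their components are $2\times2$ minors of $Du_k$, so they converge to
$u_y\times u_x$ as distributions, and hence weakly in $L^2$. Taking the scalar
product with $u_k$, we see that $J_k\rightharpoonup J$. Thus
\begin{equation}\label{weak}
\big(Du_k,\ J_k,\ \sqrt{P(w_k)}\,\big)\rightharpoonup
\big(Du,\ J,\ \sqrt{P(w)}\,\big)\qquad\text{in }L^2(\C),
\end{equation}
and $\E[u]\le\E[u_\circ]$. Since $U_k\to U_\circ$ almost everywhere, Fatou's
lemma shows that the sets $\{w>t\}$, $t>0$, have finite area.

To find the degree of $u$, choose a continuous function $\phi\ge0$,
$\phi\not\equiv0$, with support in $(s,2)$. The sets $\{w_k>s\}$ converge in
measure to a disk, so $\phi(w_k)\to\phi(w)$ in $L^2(\C)$. We can therefore pass
to the limit in~\eqref{degree} and conclude that $u\in\Sk_1$. By
Theorems~\ref{thgen} and~\ref{thuni}, $u\in\mathscr O$. After one more
translation and rotation, $u=u_\circ$. Finally, $\E[u_k]\to\E[u_\circ]$ says
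that the norms in~\eqref{weak} converge, so the convergence is strong.\qed

\end{document}
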